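\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ve}{\varepsilon}

\title{Self-shrinkers with many sheets have superlinear genus}
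\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a power bigger than one of the entropy of a properly embedded self-shrinker in $\R^{n+1}$ is bounded by the integral of $1+|A|^2$ over a ball of fixed radius. In $\R^3$ the entropy is therefore at most $C(1+g)^{1/(1+\delta)}$, where $g$ is the genus inside a fixed ball and $C,\delta>0$ are universal. In particular a self-shrinker with $k$ stacked ends needs at least of order $k^{1+\delta}$ handles. The proof rests on a monotonicity formula for the angle between pairs of tangent planes, weighted by a power of the local number of sheets.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The framework and background}
A smooth hypersurface $\Sigma^n\subset\R^{n+1}$ is a \emph{self-shrinker} if its mean curvature vector is $\vec H=-\frac12x^\perp$. Self-shrinkers model the singularities of mean curvature flow \cite{Hui}. The Gaussian density of such a singularity is the \emph{entropy}
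\[
\lambda=\lambda(\Sigma):=(4\pi)^{-n/2}\int_\Sigma e^{-|x|^2/4}\,d\Hc^n ,
\]
which one can think of as the number of sheets of $\Sigma$.

In $\R^3$ the number of sheets can be arbitrarily large. After the examples with two and three sheets in \cite{IW,Ket,HMW}, Shao and Zou \cite{SZ} constructed, for every $k\geq2$, embedded self-shrinkers with $k$ ends which are close to a plane of multiplicity $k$. They have genus $(k-1)(m-1)$, where the number $m$ of necks between adjacent sheets is taken large depending on $k$. It is natural to ask how much topology $k$ sheets really require, for a self-shrinker of any shape.

The known obstruction is linear. Following the argument of Choi and Wang \cite{CW} for minimal surfaces, Ding and Xin \cite{DX} combined a lower bound for the first eigenvalue with the Yang--Yau inequality \cite{YY}. They obtained $\lambda\leq8(1+g)$ for closed embedded self-shrinkers of genus $g$. Brendle and Tsiamis \cite{BT} extended the eigenvalue bound to the noncompact case. In higher dimensions, eigenvalue methods give lower bounds for the Gaussian integral of $|A|^2$ (see e.g.\ \cite{LZ}). A linear bound leaves open the possibility that many sheets are held together by a bounded number of handles per sheet.

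\subsection*{Brief discussion of the results}
We show that this is impossible, with a polynomial margin.

\begin{theorem*}
For every $n\geq2$ there are constants $\delta,R,C>0$ such that every properly embedded self-shrinker $\Sigma\subset\R^{n+1}$ satisfies
\[
\lambda(\Sigma)^{1+\delta}\leq C\int_{\Sigma\cap B_R}(1+|A|^2)\,d\Hc^n .
\]
If $n=2$, then $\lambda(\Sigma)\leq C\big(1+\operatorname{genus}(\Sigma\cap B_{2R})\big)^{1/(1+\delta)}$.
\end{theorem*}

Nothing is assumed about symmetry, the shape of the necks, or the behaviour at infinity. In particular $\Sigma$ may have infinite genus. Embeddedness is necessary, as a union of hyperplanes through the origin shows. In \ref{cor:main} we deduce that $k$ ends as in \cite{SZ} require genus at least $ck^{1+\delta}-1$. We also bound the density of a singularity of mean curvature flow by a sublinear power of the initial genus.

The proof gives a small $\delta$, and we do not obtain the optimal exponent. By analogy with Lawson's minimal surfaces $\xi_{m,m}$ \cite{Law}, one may expect the truth to be $\lambda\leq C\sqrt{1+g}$. That remains open.

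\subsection*{Outline of strategy and main ideas}
The motivation is the following heuristic. The gap $d$ between two nearby sheets is nearly a Jacobi field, so $\log d$ is strictly superharmonic, and necks must make up for this. If we sum over all \emph{pairs} of sheets, the gain grows faster than the number of sheets, while one neck still contributes a bounded amount.

A general self-shrinker has no decomposition into sheets, so we use smooth substitutes. The number of sheets near $y$ at scale $\sqrt s$ is a Gaussian density $\Theta(y,s)$. Their relative tilt is a Gaussian average $\tilde J(y,s)$ of $|\nu_x\wedge\nu_y|^2/s$. We differentiate $\int\Theta^{\delta-1}\tilde J$ in $s$. As $s\to0$ this quantity tends to a multiple of $\int|A|^2$. Its derivative contains a term whose total integral has order $\lambda^{1+\delta}/\delta$, and a quadratic form $\Kc$ in the tangent planes.

The main local fact is that $\Kc$ is nonnegative up to an error of higher order (\ref{prop:local}). The error has three sources:
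\begin{enumerate}[(i)]
\item sparse sheets lying next to a much denser group;
\item twisting of the average tangent plane, as around the axis of a helicoid;
\item regions where many sheets bend together, as in nested necks.
\end{enumerate}
The first two are charged to smaller scales, with small constants. The third is charged to smaller scales with a factor $\delta$, and this is where $\delta$ must be small.

Several ingredients have older sources. The superharmonicity of the logarithm of the distance between minimal surfaces appears in \cite{MR,Neel}. The use of two-point functions to exploit embeddedness is surveyed in \cite{Bre}. Integrals of a power of the density over all scales are the potentials of Hedberg and Wolff \cite{HW}, and the final absorption is a form of Widman's hole filling \cite{Wid}. A different monotone quantity that detects multiple sheets was found by Sun, Wang and Xue \cite{SWX}.

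\subsection*{Organisation of the presentation}
Section \ref{S:not} fixes the notation and the weights. Section \ref{S:mon} contains the monotonicity formula and Section \ref{S:loc} the local inequality. They are combined in Section \ref{S:int}. In Section \ref{S:err} we estimate the error, and in Section \ref{S:main} we prove the main results.

\section{Elementary Geometry and Notation}\label{S:not}

\subsection*{General notation and conventions}
\begin{notation}
We fix a properly embedded self-shrinker $\Sigma\subset\R^{n+1}$ with unit normal $\nu$, and $\delta\in(0,1/20]$.
\begin{enumerate}[(i)]
\item $M=\nu\otimes\nu$, $P=\mathrm{Id}-M$, and $\theta=\theta(x,y)=|\nu_x\wedge\nu_y|=|M_x-M_y|/\sqrt2$. Also $u\odot u'=u\otimes u'+u'\otimes u$.
\item $\nabla$ is the gradient on $\Sigma$ and $\Lc=\Delta_\Sigma-\frac12y\cdot\nabla$. Integrals written without a measure are taken over $\Sigma$, or its intersection with the indicated set, with respect to $\Hc^n$.
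\item The constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $n$ and on any indicated parameters. They never depend on $\Sigma$, $\delta$, or the radius $R$ below.
\end{enumerate}
\end{notation}

A proper self-shrinker has Euclidean volume growth \cite{DX}, and $\lambda$ is the supremum of its Gaussian area ratios over all centres and scales \cite[Lemma 7.10]{CM}. Hence there is $R_0=R_0(n)$ such that for all $x$ and $\varrho$
\begin{equation}\label{eq:area}
\Hc^n(\Sigma\cap B_\varrho(x))\lesssim\lambda\varrho^n,\qquad\Hc^n(\Sigma\cap B_{R_0})\gtrsim\lambda .
\end{equation}

\begin{definition}
Let $R\geq R_0+1$, to be fixed in \ref{prop:int}. For $y\in B_R$ we set
\[
\psi=\min\{1,R-|y|\},\quad b=|y|+1/\psi,\quad\chi=\psi^N,\quad w=\chi e^{-|y|^2/4},\quad d\mu=w\,d\Hc^n|_{\Sigma\cap B_R}.
\]
We denote scales by $s=r^2>0$, and write
\[
D=s\partial_s,\qquad\ve(y,s)=rb(y)^2,\qquad\iint f=\int_0^\infty\!\!\int f\,d\mu\,\frac{ds}s,\qquad E=\int|A|^2d\mu .
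\]
\end{definition}

The powers $b^j$ which occur below are bounded in terms of $n$, and we fix $N=N(n)$ much larger than all of them. Thus $\int b^jd\mu\lesssim\lambda\lesssim\mu(\Sigma)$ and $|\nabla\log w|\lesssim b$. Moreover
\begin{equation}\label{eq:near}
b(x)/3\leq b(y)\leq3b(x),\quad w(x)\sim w(y)\qquad\text{if }\ve(y,s)\leq1\text{ and }|x-y|\leq\sqrt r/2 .
\end{equation}

\subsection*{Gaussian densities}
\begin{definition}
For $x\in\Sigma$, $y\in\R^{n+1}$ and $s>0$ we set $q=(1+s)^{-1/2}$, $t=sq^2=1-q^2$, and
\[
v=x-qy,\qquad\bar v=y-qx,\qquad a=\bar v\cdot\nu_x,\qquad\rho=(4\pi t)^{-n/2}e^{-|v|^2/4t}.
\]
Integrating in $x$, we define $F(y,s)=\int\rho$. For $y\in\Sigma$ we define $I(y,s)=\int\rho\,\theta^2$ and $J=I/s$.
\end{definition}

\begin{lemma}\label{lem:F}
For every vector field $Z(x)$ of polynomial growth,
\begin{equation}\label{eq:FV}
\int\rho\,\big[2t\operatorname{div}_\Sigma Z-v\cdot Z-qa\,\nu_x\cdot Z\big]=0 .
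\end{equation}
The ambient gradient of $F$ is $-\frac1{2s}\int\rho\,a\nu_x$, and $DF=\frac1{4s}\int\rho\,a^2$. For $y\in\Sigma$, the function $F$ increases from $1$ to $\lambda$ as $s$ runs over $(0,\infty)$, and
\[
|\nabla F|^2\leq DF\cdot J,\qquad\Lc F=\frac1{4st}\int\rho\,\big[a^2-(v\cdot\nu_y)^2\big].
\]
\end{lemma}
\begin{proof}
\eqref{eq:FV} is the first variation formula for $\rho Z$, because $v-tx=-q\bar v$. Using $ty=\bar v+qv$ we compute
\begin{equation}\label{eq:Drho}
D\log\rho=-\frac{nq^2}2-\frac{q\,v\cdot\bar v}{4t},\qquad\Lc_y\rho=\frac{D\rho}t-\frac{(v\cdot\nu_y)^2}{4st}\rho .
\end{equation}
A constant $Z$ gives the gradient, and $Z=\bar v$ gives $DF$, which is Huisken's formula \cite{Hui}. The rest follows from \eqref{eq:Drho} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection*{The weights}
The function $F$ need not be doubling in $s$, so we replace it by a doubling majorant.

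\begin{definition}
For a function $f$ of $s$ we set
\[
\tilde f(s)=10\int_s^\infty\Big(\frac s\sigma\Big)^{10}f(\sigma)\frac{d\sigma}\sigma,\qquad\hat f(s)=\int_s^\infty\Big(\frac s\sigma\Big)^{20}f(\sigma)\frac{d\sigma}\sigma .
\]
We then define
\[
\Theta=\tilde F,\qquad\omega(s)=10\int_0^s\Big(\frac\sigma s\Big)^{10}\Theta(\sigma)^{\delta-1}\frac{d\sigma}\sigma,\qquad\omega^*=\omega-\Theta^{\delta-1}.
\]
\end{definition}

\begin{lemma}\label{lem:weights}
The following hold.
\begin{enumerate}[(i)]
\item $F\leq\Theta\leq\lambda$, $D\Theta=10(\Theta-F)$, $s\tilde J\leq\Theta$, $|\nabla\Theta|^2\leq D\Theta\cdot\tilde J$, and $\Theta(x,s)\leq e^{4|x-y|/r}\Theta(y,s)$.
\item If $\sigma\leq s$, then $(\sigma/s)^{10}\Theta(s)\leq\Theta(\sigma)\leq F(s)+(\sigma/s)^{10}\Theta(s)$.
\item $\omega^*\geq0$, $\omega$ is nonincreasing in $s$, and $s^{10}\omega$, $s^{10}\omega^*$ are nondecreasing. For $f\geq0$,
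\[
\iint\Theta^{\delta-1}\tilde f=\iint\omega f,\qquad(1-\delta)\iint\Theta^{\delta-2}D\Theta\,\tilde f=10\iint\omega^*f .
\]
\item Where $F\leq\Theta/4$ we have $\omega\lesssim\omega^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $D\tilde f=\widetilde{Df}=10(\tilde f-f)$. Thus (i) and (ii) follow from \ref{lem:F}; the ambient gradient of $\Theta$ is at most $(D\Theta\cdot\Theta/s)^{1/2}$. Integration by parts gives
\[
\omega^*=(1-\delta)\int_0^s(\sigma/s)^{10}\Theta^{\delta-2}D\Theta\,\frac{d\sigma}\sigma ,
\]
and (iii) follows by Fubini's theorem. In (iv), part (ii) gives $\Theta(s/2)\leq\Theta(s)/3$. Hence $\Theta(\sigma)^{\delta-1}-\Theta(s)^{\delta-1}\geq\frac12\Theta(\sigma)^{\delta-1}$ for $\sigma\leq s/2$, and $\omega^*(s)\geq2^{-11}\omega(s/2)$.
\end{proof}

\subsection*{Local mass and excess}
\begin{definition}
We set $\langle f\rangle_{y,s}=r^{-n}\int e^{-|x-y|/r}f(x)$, and for $y\in\Sigma\cap B_R$
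\[
U=\langle1\rangle,\qquad X=\langle\theta^2\rangle+\ve^2U,\qquad\beta=(X/U)^{1/2}.
\]
We let $V=U$ where $\ve\leq1$, and $V=F$ elsewhere.
\end{definition}

Notice that $U(x,s)\leq e^{|x-y|/r}U(y,s)$, and that $\ve\leq\beta\leq2$ where $\ve\leq1$.

\begin{lemma}\label{lem:comp}
For $s\geq b^2$ we have $F\gtrsim\lambda$. Where $\ve\leq1$ the following hold.
\begin{enumerate}[(i)]
\item With $\rho_0=(4\pi s)^{-n/2}e^{-|x-y|^2/4s}$ we have $|\rho-\rho_0|\lesssim\ve r^{-n}e^{-|x-y|^2/6s}$. In particular $F+DF\lesssim U$ and $I\lesssim X$.
\item $U\lesssim\hat F\lesssim\Theta$ and $X\lesssim\hat I+\ve^2\hat F$.
\end{enumerate}
Consequently $\tilde V\lesssim\Theta$ everywhere.
\end{lemma}
\begin{proof}
If $s\geq b^2$, then $q|y|\leq1$ and $t\geq1/2$, so the first claim follows from \eqref{eq:area}. Part (i) holds because $|v-(x-y)|\leq\ve r$ and $s\leq\ve^2$.

For $\sigma\leq4b^{-2}$ the kernel $\rho$ at scale $\sigma$ is $\gtrsim\sigma^{-n/2}$ on $B_{\sqrt\sigma}(y)$. Hence $\hat\rho\gtrsim r^{-n}e^{-|x-y|/r}$ for $|x-y|\leq1/b$. Since $1/b\geq\sqrt r$, the remaining $x$ contribute $\lesssim\lambda r^{62}$ to $U$. The first claim gives $\hat F\gtrsim\lambda(s/b^2)^{20}\geq\lambda r^{60}$. This proves (ii). The last claim holds because $\tilde{\hat F}\lesssim\Theta$.
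\end{proof}

We call a quantity \emph{negligible} if it is $\lesssim\lambda^{1+\delta}$. The constant may depend on auxiliary parameters, but not on $\delta$.

\begin{lemma}\label{lem:avg}
The following hold.
\begin{enumerate}[(i)]
\item If $\ve(y,s)\leq1$ and $\sigma\leq s$, then $r^{-n}\int_{B_r(y)}F(\cdot,\sigma)^{-1}\lesssim(s/\sigma)^{1/2}$. The same holds with $U$ in place of $F$, for any $y$.
\item If $\ve(y,s)\leq1$, then $r^{-n}\int_{B_r(y)}\omega\lesssim U^\delta(U/\Theta)^{9/10}$.
\item Let $\Gamma(x,y)=r^{-n}e^{-|x-y|^2/20s}\mathbf 1_{\{|x-y|\leq\sqrt r/2\}}$. For $f\geq0$ and each $s$,
\[
\int_{\{\ve\leq1\}}\omega U^{-\delta}\Big(\frac\Theta U\Big)^{9/10}\Big(\int\Gamma(x,y)f(x)\Big)d\mu(y)\lesssim\int f\,d\mu .
\]
\item $\iint_{\{\ve\leq1\}}\omega U\ve^{13/6}/s$ is negligible. For fixed $c>0$, so is $\iint_{\{\ve\geq c\}}\omega\lambda b^j/s$.
\end{enumerate}
\end{lemma}
\begin{proof}
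Cover $B_r(y)$ by $O((s/\sigma)^{(n+1)/2})$ balls of radius $\sqrt\sigma/2$. On each such ball $B$ both $F(\cdot,\sigma)$ and $U(\cdot,\sigma)$ are $\gtrsim\sigma^{-n/2}\Hc^n(\Sigma\cap B)$. This gives (i).

By \ref{lem:weights} we have $\Theta(\sigma)^{\delta-1}\leq F(\sigma)^{\delta-1/10}((\sigma/s)^{10}\Theta(s))^{-9/10}$. H\"older's inequality and (i) bound the left side of (ii) by a constant times
\[
\Theta^{-9/10}U^{9/10+\delta}\int_0^s(\sigma/s)^{1-1/20}\frac{d\sigma}\sigma .
\]
For (iii), integrate first in $y$, and use (ii) on balls of radius $r$ together with \eqref{eq:near}.

For (iv), insert the definition of $U$ and integrate first in $y$. By (ii) and $wb^j\lesssim e^{-|y|/2}$ we get $\int_{\{\ve\leq1\}}\omega Ub^jd\mu\lesssim\lambda^{1+\delta}$. Since $\ve^{13/6}/s=r^{1/6}b^{13/3}$ and $r\leq1$, the first claim follows. As $\omega$ is nonincreasing, the second integral is $\lesssim_c\lambda\int b^{j+4}\omega(y,c^2b^{-4})\,d\mu$. The set $\{2^i\leq b<2^{i+1}\}$ is covered by $O_c(2^{3i(n+1)})$ balls to which (ii) applies, and there $w\lesssim2^{-Ni}$. We sum over $i$.
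\end{proof}

\section{The monotonicity formula}\label{S:mon}

\begin{definition}
We define $\Kc=\Lc F-DJ-DF$ and $\mathcal E(s)=\int\Theta^{\delta-1}\tilde J\,d\mu$.
\end{definition}

\begin{lemma}\label{lem:K}
We have $|\Kc|\lesssim\lambda b^2/s$. Where $\ve\leq1$,
\[
s\Kc=\int\rho_0\Big[\frac n2\theta^2-\frac{|(x-y)\wedge\nu_x\wedge\nu_y|^2}{4s}-s|\vec H(y)|^2\Big]+O(\ve X).
\]
\end{lemma}
\begin{proof}
Put $\alpha=v\cdot\nu_x$, $\alpha'=v\cdot\nu_y$, $c=\nu_x\cdot\nu_y$, $\eta=y\cdot\nu_x$ and $h=y\cdot\nu_y$. By \eqref{eq:FV} with $Z=\alpha'\nu_y$ we have $\int\rho\,2t\theta^2=\int\rho\,(\alpha'^2+qa\alpha'c)$. With \ref{lem:F} and \eqref{eq:Drho} this gives
\[
s(\Lc F-DJ)=\frac1{4t}\int\rho\,\big[a^2+\alpha'^2+2qa\alpha'c+2ntq^2\theta^2+q\theta^2v\cdot\bar v\big].
\]
We substitute $\bar v=-qv+ty$ and $a=-q\alpha+t\eta$, and use
\[
|v\wedge\nu_x\wedge\nu_y|^2=\theta^2|v|^2-\alpha^2-\alpha'^2+2c\alpha\alpha' .
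\]
The result is
\[
s\Kc=\int\rho\Big[\frac n2q^2\theta^2-\frac{|v\wedge\nu_x\wedge\nu_y|^2}{4s}+\frac{\alpha'^2-a^2}4-\frac q2\eta(\alpha-c\alpha')+\frac t4\eta^2+\frac q4\theta^2v\cdot y\Big].
\]
The first claim follows. Now let $\ve\leq1$, so that $r+r|y|\lesssim\ve\leq\beta$. The third and last terms contribute $O(\ve X)$, since $|\alpha'^2-\alpha^2|\lesssim\theta|v|^2$. The fifth contributes $\frac s4h^2F+O(\ve X)$.

For the fourth term we use $|\alpha-c\alpha'|\leq\theta|v|$ and $|\eta-ch|\leq\theta|y|$, which give
\[
\eta(\alpha-c\alpha')=h(c\alpha-\alpha')+O(\theta^2|v||y|).
\]
By \eqref{eq:FV} with $Z=\nu_y$ we have $\int\rho(c\alpha-\alpha')=t\int\rho\,c(\alpha+q\eta)$. So the fourth term contributes $-\frac s2h^2F+O(\ve X)$. Finally $h^2/4=|\vec H(y)|^2$, and we replace $\rho$, $v$, $q$ by $\rho_0$, $x-y$, $1$ using \ref{lem:comp}(i).
\end{proof}

\begin{proposition}[Monotonicity formula]\label{prop:mon}
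We have $\mathcal E(0^+)=2E$, $\mathcal E\geq0$, and
\[
-D\mathcal E=\int\Big[\Theta^{\delta-1}\big(D\Theta+\tilde\Kc+\nabla\Theta\cdot\nabla\log\chi\big)+(1-\delta)\Theta^{\delta-2}\big(D\Theta\,\tilde J-|\nabla\Theta|^2\big)\Big]d\mu .
\]
\end{proposition}
\begin{proof}
Differentiate $\mathcal E$, insert $D\tilde J=\Lc\Theta-D\Theta-\tilde\Kc$, and integrate the term with $\Lc\Theta$ by parts.

Since $\Sigma$ is smooth and embedded, there is a constant $C_\Sigma$ with
\begin{equation}\label{eq:emb}
\theta(x,y)\leq C_\Sigma|x-y|\qquad\text{for }x\in\Sigma,\ y\in\Sigma\cap\bar B_R .
\end{equation}
So $J$ is bounded. As $s\to0$ we have $J\to2|A|^2$ and $\Theta\to1$, and we conclude by dominated convergence.
\end{proof}

\section{The local inequality}\label{S:loc}

In this section $s$ is fixed and $\ve(y,s)\leq1$.

\begin{definition}
For $z\in\R^{n+1}$ let $\gamma(x)=e^{-|x-z|^2/2s}$ and
\[
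\Rc(z)=r^{-n-1}\int\gamma\,\big((x-z)\wedge\nu\big)\otimes\nu\ \in\ \Lambda^2\R^{n+1}\otimes\R^{n+1}.
\]
An \emph{axis} at $z$ is a unit vector $e$ minimizing $\langle|\nu\wedge e|^2\rangle_{z,s}$. We let $\Rc^\perp(z)$ be the component of $\Rc(z)$ in $\Lambda^2(e^\perp)\otimes\R^{n+1}$. Taking suprema over all $z$ and all axes at $z$, we define at $(y,s)$
\[
\fr=\sup e^{-|z-y|^2/8s}\frac{|\Rc(z)|}U,\qquad\ft=\sup e^{-|z-y|^2/8s}\frac{|\Rc^\perp(z)|}U,\qquad\fe=\min\{\fr,\beta^{4/3}+\ft\}+\ve\beta .
\]
Finally we define
\[
\fd(y,s)=\inf_B\ r^{-n}\int e^{-|x-y|^2/s}\Big|M_x-M_y-B\Big(\frac{x-y}r\Big)\odot\nu_y\Big|^2 .
\]
The infimum is over linear maps $B=P_yBP_y$ with $|B|^2\leq C_0\fe$ and $|B|F(y,s/8)\leq C_0\beta U$. The constant $C_0=C_0(n)$ is fixed in the next proof.
\end{definition}

One may think of $\fr$ as the common bending of the sheets, of $\ft$ as their twist, and of $\fd$ as the part of the tilt which common bending does not explain.

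\begin{proposition}\label{prop:local}
We have $\fr\lesssim\beta$, and so $\ve^2\leq\fe\lesssim\beta$. For every Lipschitz $\phi\geq0$ on $\Sigma$ supported in $\{\ve\leq1\}$,
\[
\int\phi\,\fd\lesssim\int\phi\,s\Kc+C\int U\fe\,(\beta\phi+r|\nabla\phi|),
\]
where $C=C(n)$.
\end{proposition}
\begin{proof}
We rescale so that $r=1$, and write $\gamma_x=\gamma(x)$. The kernel $\rho_0$ is a constant multiple of $\int\gamma_x\gamma_y\,dz$. For fixed $x,y$, the measure $\gamma_x\gamma_y\,dz$ is Gaussian with mean $(x+y)/2$ and covariance $\frac12\mathrm{Id}$. Put $\pi=\nu_x\wedge\nu_y$. Since $\sum_i|e_i\wedge\pi|^2=(n-1)\theta^2$ for an orthonormal basis, \ref{lem:K} shows that $\int\phi\,s\Kc$ is a constant multiple of $\int Q(z)\,dz$, up to $O(\int\phi\,\ve X)$. Here
\[
Q(z)=\int\!\!\int\gamma_x\gamma_y\phi(y)\Big[\frac12\theta^2+\big\langle(x-z)\wedge\pi,(y-z)\wedge\pi\big\rangle-|\vec H(y)|^2\Big].
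\]
We fix $z$ and an axis $e$, and move $z$ to the origin.

\emph{Step 1: moments.}
Write $x=x'+x_ee$ and $\nu=\nu'+\nu_ee$. Put $\vartheta=|\nu'|$ and $\xi=\nu_e\nu'$. The indices $i,j,k$ refer to an orthonormal basis of $e^\perp$, and repeated indices are summed. In terms of the original $r\leq1$ and $z$, let $\ve_0=r(1+|z|)$ and $h_0=\frac r2z\cdot e$. The self-shrinker equation gives $|\vec H|\leq\ve_0(1+|x|)$ and
\[
\vec H\cdot e=-h_0+O(\ve_0\vartheta+\ve_0^2|x|),\qquad|\vec H|^2=h_0^2+O\big(\ve_0^2\vartheta+\ve_0^3(1+|x|)^2\big).
\]
Let $U_0=\int e^{-|x|}$ and $\beta_0^2=\ve_0^2+U_0^{-1}\int e^{-|x|}\vartheta^2$. Because $e$ is an axis, every $y$ with $\ve(y,s)\leq1$ satisfies
\begin{equation}\label{eq:conv}
e^{-|y|}U(y)\leq U_0\leq e^{|y|}U(y),\qquad\ve_0\lesssim e^{|y|}\ve(y),\qquad\beta_0+\vartheta(y)\lesssim e^{|y|}\beta(y).
\end{equation}
Set $u=\int\gamma$, $u_\phi=\int\gamma\phi$, $p=\phi(\vartheta+\beta_0)+|\nabla\phi|$, and
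\[
N_1=\int\gamma^{3/4}p,\qquad N_2=\int\gamma^{3/4}(\vartheta+\beta_0)p .
\]
We apply the first variation formula to $\gamma\phi e_i$, $\gamma\phi x_ie_j$ and $\gamma\phi e$. Since $Px\cdot e=x_e\vartheta^2-x'\cdot\xi$ and $|\nabla\phi\cdot e|\leq\vartheta|\nabla\phi|$, we obtain
\begin{equation}\label{eq:mom}
\int\gamma\phi\,x'=O(N_1),\qquad\int\gamma\phi\,(x_ix_j-\delta_{ij})=O(N_1),\qquad\int\gamma\phi\,x'\cdot\xi=h_0u_\phi+O(N_2).
\end{equation}
The same holds for $\phi=1$, with $\beta_0U_0$ and $\beta_0^2U_0$ in place of $N_1$ and $N_2$.

Let $S_{ij}=\int\gamma\,x_i\xi_j$. We write $\Rc_{ie;j}$ for the coefficient of $(e_i\wedge e)\otimes e_j$ in $\Rc$, and similarly for the other coefficients. Then
\begin{equation}\label{eq:Rcomp}
\Rc_{ie;j}=S_{ij}+O(\beta_0^2U_0),\qquad|\Rc_{ie;e}|+|\Rc_{ij;k}|\lesssim\beta_0^2U_0,\qquad S_{ii}=h_0u+O(\beta_0^2U_0).
\end{equation}
For $\Rc_{ie;e}$ we used that its integrand is $Px\cdot e_i+O(\vartheta^2|x|)$, and that $\int\gamma\,Px\cdot e_i=\int\gamma\,\vec H\cdot e_i$. It follows that $|\Rc|\lesssim\min\{1,\beta_0\}U_0$. With \eqref{eq:conv} this gives $\fr\lesssim\beta$.

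\emph{Step 2: the bilinear term.}
The function $T(y)=\int\gamma_x\langle x\wedge\pi,y\wedge\pi\rangle$ is linear in $\Rc$. We have
\[
\langle e_i\wedge e\wedge\nu_y,\ y\wedge e_j\wedge\nu_y\rangle=-y_i\xi_j+\delta_{ij}\,y'\cdot\xi+O(\vartheta^2|y|),
\]
where $\xi$ and $\vartheta$ are evaluated at $y$. The coefficient of $\Rc_{ie;e}$ in $T$ is $O(\vartheta^2|y|)$. The coefficients of $\Rc^\perp$ are linear functions of $y'$, up to $O(\vartheta|y|)$. Thus for some $\ell$ with $|\ell|\lesssim|\Rc^\perp|$,
\begin{equation}\label{eq:T}
T(y)=-\Rc_{ie;j}\,y_i\xi_j+\Rc_{ie;i}\,y'\cdot\xi+\ell\cdot y'+O\big((|\Rc^\perp|\vartheta+|\Rc|\vartheta^2)|y|\big).
\end{equation}
The term with $\vec H$ contributes $-h_0^2uu_\phi+O(\ve_0^2U_0N_1)$ to $Q$. Let $W=\beta_0^{4/3}U_0+|\Rc^\perp|$ and let $C_1$ be a large constant. We distinguish two cases.

\emph{Case 1: $|\Rc|\leq C_1W$.} By \eqref{eq:T} and \eqref{eq:mom} we have $|\int\gamma\phi T|\lesssim|\Rc|N_1$. By \eqref{eq:Rcomp} we have $h_0^2uu_\phi\lesssim(|\Rc|+\ve_0\beta_0U_0)N_1$. We set $\hat B=0$.

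\emph{Case 2: $|\Rc|>C_1W$.} Then $\beta_0\leq1$ and $|S|\sim|\Rc|$. We set $\hat Bx'=u^{-1}S_{ij}x_ie_j$. By Cauchy--Schwarz $|S|^2\lesssim\beta_0^2U_0u$, and therefore
\begin{equation}\label{eq:Bhat}
|\hat B|\lesssim\beta_0^2U_0/|S|\lesssim\beta_0^{2/3},\qquad|\hat B|u\lesssim\beta_0U_0 .
\end{equation}
From \eqref{eq:T}, \eqref{eq:mom} and \eqref{eq:Rcomp},
\[
\int\gamma\phi\,T=-u\int\gamma\phi\,\xi\cdot\hat By'+h_0^2uu_\phi+O(WN_1+|\Rc|N_2).
\]
The term $h_0^2uu_\phi$ cancels the contribution of $\vec H$. Next we integrate the identity
\[
\tfrac12|M_x-M_y-\hat B(x'-y')\odot e|^2=\theta^2-2(\xi_x-\xi_y)\cdot\hat B(x'-y')+|\hat B(x'-y')|^2
\]
against $\gamma_x\gamma_y\phi(y)$. By \eqref{eq:mom} and \eqref{eq:Bhat}, the last two terms give, up to $O(WN_1)$,
\[
-2\Big(uu_\phi|\hat B|^2+u\int\gamma\phi\,\xi\cdot\hat By'\Big)+2uu_\phi|\hat B|^2=-2u\int\gamma\phi\,\xi\cdot\hat By' .
\]

\emph{Step 3: conclusion.}
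In both cases we have shown that
\[
Q=\frac14\int\!\!\int\gamma_x\gamma_y\phi\,|M_x-M_y-\hat B(x'-y')\odot e|^2+O\big((\min\{|\Rc|,W\}+\ve_0\beta_0U_0)N_1+|\Rc|N_2'\big),
\]
where $N_2'=0$ in Case 1 and $N_2'=N_2$ in Case 2. We have $|\Rc|\lesssim\beta_0U_0$, and $\vartheta+\beta_0\leq2$ in Case 2. So by \eqref{eq:conv} the error is
\[
\lesssim\int e^{-|y|^2/8}\,U\fe\,(\beta\phi+|\nabla\phi|).
\]

Now let $|y|\leq1$, so that $\gamma_x\gtrsim e^{-|x-y|^2}$ and $u\gtrsim F(y,s/8)$. Extend $\hat B$ by $\hat Be=0$. By \eqref{eq:Bhat}, the map $B=\pm P_y\hat BP_y$ is admissible for $\fd(y,s)$ if $C_0$ is large. With the right sign, replacing $\hat B(x'-y')\odot e$ by $B(x-y)\odot\nu_y$ changes the integral in $x$ by at most a factor $2$ and a term $O(|\hat B|^2\vartheta(y)^2U)=O(U\fe\beta)$. Hence the main term of $Q$ is at least $c\int_{B_1(z)}\phi\,(\fd-CU\fe\beta)$. We integrate in $z$.
\end{proof}

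\begin{lemma}\label{lem:grad}
$r|\nabla F(y,s/8)|\lesssim\big(DF(y,s/8)\,\fd\big)^{1/2}+U\fe^{1/2}\beta$, where $\fd,U,\fe,\beta$ are evaluated at $(y,s)$.
\end{lemma}
\begin{proof}
Take $\rho,a,v$ at scale $s/8$, so that $\rho\lesssim r^{-n}e^{-|x-y|^2/s}$. By \ref{lem:F},
\[
\nabla F=-\frac4s\int\rho\,a\,P_y(M_x-M_y)\nu_x .
\]
Let $B$ be admissible, and subtract $B(\frac{x-y}r)\odot\nu_y$ from $M_x-M_y$. By Cauchy--Schwarz the difference gives the first term of the estimate. What is left is
\[
-\frac4{sr}B\int\rho\,a(\nu_x\cdot\nu_y)(x-y)=\frac4{sr}B\int\rho\,(v\cdot\nu_y)v+O(|B|\beta U/r).
\]
For a unit vector $\tau\perp\nu_y$, \eqref{eq:FV} with $Z=(v\cdot\nu_y)\tau$ gives $|\int\rho(v\cdot\nu_y)(v\cdot\tau)|\lesssim s\beta U$. We conclude using $|B|^2\lesssim\fe$.
\end{proof}

\section{The integrated inequality}\label{S:int}

\begin{definition}
We define
\[
\Bc=\iint_{\{\ve\leq1\}}\frac{\omega U\beta^{13/6}}s,\qquad\Gc=\iint\omega^*J+\Bc+\frac{\lambda^{1+\delta}}\delta,\qquad\Xc=\iint_{\{\ve\leq1\}}\frac{\omega U\fe\beta}s .
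\]
\end{definition}

By \eqref{eq:emb} and \ref{lem:weights}(iii), $\Gc$ is finite. Negligible quantities are $\lesssim\delta\Gc$. We also record that
\begin{equation}\label{eq:star}
\iint_{\{\ve\leq1\}}\frac{\omega^*X}s\lesssim\iint\omega^*(J+b^4F)\lesssim\iint\omega^*J+\frac{\lambda^{1+\delta}}\delta .
\end{equation}
The first inequality follows from \ref{lem:comp}(ii) and the monotonicity of $s^{10}\omega^*$. The second holds because $\int\omega^*F\,\frac{ds}s\leq\int\Theta^{\delta-1}D\Theta\,\frac{ds}s\leq\lambda^\delta/\delta$.

\begin{proposition}\label{prop:int}
If $R=R(n)$ is large enough, then $\Gc\lesssim E+\lambda/\delta+\Xc+\lambda^{1+\delta}$.
\end{proposition}
\begin{proof}
We may assume $\Xc<\infty$. Set
\[
\Ac=\iint_{\{\ve\leq1\}}\omega\fd/s,\qquad\mathcal P=\iint\Theta^{\delta-2}|\nabla\Theta|^2,\qquad\mathcal Q=\iint\Theta^{\delta-2}(D\Theta\,\tilde J-|\nabla\Theta|^2).
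\]
The integrand of $\mathcal Q$ is nonnegative, and $\mathcal P+\mathcal Q\sim\iint\omega^*J<\infty$.

\emph{Step 1: the gradient.}
By Cauchy--Schwarz, $\tilde V\lesssim\Theta$ and \ref{lem:weights}(iii), we have $\mathcal P\lesssim\iint\omega|\nabla F|^2/V(8s)$. Where $\ve(8s)\leq1$ we apply \ref{lem:grad}. Elsewhere $|\nabla F|^2/F\leq DF/s\lesssim\lambda b^2/s$, which is negligible by \ref{lem:avg}(iv). Hence
\begin{equation}\label{eq:P}
\mathcal P\lesssim\Ac+\Xc+\lambda^{1+\delta}.
\end{equation}

\emph{Step 2: integrating the monotonicity formula.}
We integrate \ref{prop:mon} over $s\geq s_1$. Let $\omega_1\leq\omega$ be defined like $\omega$, but with the integral taken over $s_1\leq\sigma\leq s$. Let $\Ac_1$ be $\Ac$ with $\omega_1$ in place of $\omega$. The term with $\tilde\Kc$ is $\iint\omega_1\Kc$.

We apply \ref{prop:local} with $\phi=\omega_1w\kappa(\ve)$, where $\kappa=1$ on $[0,\frac12]$ and $\kappa=0$ on $[1,\infty)$. Then $r|\nabla\phi|\lesssim w(\ve\omega+r\omega')$, where
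\[
\omega'=10\int_0^s(\sigma/s)^{10}\Theta^{\delta-2}|\nabla\Theta|\frac{d\sigma}\sigma .
\]
By Cauchy--Schwarz and Fubini,
\[
\iint V\omega'^2/\omega\leq\iint\Theta^{\delta-3}|\nabla\Theta|^2\,\tilde V\lesssim\mathcal P .
\]
The set $\{\ve\geq\frac12\}$ contributes negligibly, by \ref{lem:K} and \ref{lem:avg}(iv). Using Young's inequality and $\fe\lesssim\beta$, we get for every $\epsilon>0$
\[
\iint\omega_1\Kc\geq c\Ac_1-\epsilon\mathcal P-C_\epsilon\Xc-C\lambda^{1+\delta}.
\]

The term with $\nabla\log\chi$ is at most $\iint\omega_1|\nabla F||\nabla\log\chi|$ in absolute value. Where $\ve(8s)>1$ we have $|\nabla F|\lesssim\lambda b/s$, which is negligible. Elsewhere we use \ref{lem:grad}, $r|\nabla\log\chi|\lesssim\ve\leq\fe^{1/2}$, and $\int\omega DF\,\frac{ds}s\leq\lambda^\delta/\delta$. So this term is at most
\[
\frac c2\Ac_1+C\frac{\lambda^\delta}\delta\int|\nabla\log\chi|^2d\mu+C\Xc+C\lambda^{1+\delta}.
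\]
By \eqref{eq:area} we have $\int|\nabla\log\chi|^2d\mu\lesssim e^{-R}\lambda$. On the other hand
\[
\iint\Theta^{\delta-1}D\Theta=\frac{\lambda^\delta-1}\delta\,\mu(\Sigma),\qquad\mu(\Sigma)\sim\lambda .
\]
We now fix $R$ large, let $s_1\to0$, and absorb $\epsilon\mathcal P$ by \eqref{eq:P}. This gives
\begin{equation}\label{eq:AG}
\Ac+\iint\omega^*J+\frac{\lambda^{1+\delta}}\delta\lesssim E+\frac\lambda\delta+\Xc+\lambda^{1+\delta}.
\end{equation}

\emph{Step 3: the term $\Bc$.}
Let $L\geq8$ be large, let $\eta$ be small depending on $L$, and put $S=Ls$. The set where $\ve(S)>1$ contributes negligibly, so we assume $\ve(S)\leq1$. Where $\omega^*(S)\geq\eta\,\omega(S)$, the integrand of $\Bc$ at $s$ is $\lesssim_L\omega^*(S)X(S)/S$, which \eqref{eq:star} controls.

Suppose instead that $\omega^*(S)<\eta\,\omega(S)$. By the definition of $\omega$,
\[
\omega^*(S)\geq(2L)^{-10}\big(\omega(s/2)-\Theta(S)^{\delta-1}\big).
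\]
For small $\eta$ this gives $\omega(s)\leq2\omega(S)$ and $\Theta(S)\leq\frac87\Theta(s/2)$. By \ref{lem:weights}(ii) it follows that $F(s)\geq\Theta(S)/2$. Therefore $F(S/8)$, $U(s)$, $U(4s)$ and $U(S)$ are all $\sim\Theta(S)$. In particular every $B$ admissible for $\fd(S)$ satisfies $|B|\lesssim\beta(S)$.

We compare $M_x-M_y$ with $B(\frac{x-y}{\sqrt S})\odot\nu_y$ on $B_{\sqrt S}(y)$, and use the decay of the kernel outside this ball. This gives
\[
X(s)\leq C_L\fd(S)+CL^{-1}X(S).
\]
Since $\beta\leq2$, the integrand of $\Bc$ at $s$ is at most $C_L\omega(S)\fd(S)/S$ plus $CL^{-1/12}$ times the integrand of $\Bc$ at $S$. We fix $L$ large and absorb the last term. The proposition now follows from \eqref{eq:AG}.
\end{proof}

\section{The estimate of the error}\label{S:err}

In this section we prove the following.

\begin{proposition}\label{prop:err}
For every $\epsilon>0$ there is $C_\epsilon=C(n,\epsilon)$ such that $\Xc\leq\epsilon\Gc+C_\epsilon(E+\delta\Gc)$.
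\end{proposition}

By \ref{lem:avg}(iv) we may restrict $\Xc$ to $\{\ve\leq\ve_1\}$, where $\ve_1\leq1/9$ is as small as we like in terms of the other parameters. We do so throughout this section. In particular the balls $B_{\Lambda r}(y)$ below lie in $B_{\sqrt r/2}(y)$, and on the latter ball $\ve\leq1$.

\begin{lemma}\label{lem:m}
For every $\Lambda\geq1$ and every locally Lipschitz matrix field $m$ on $\Sigma$ with $|m|\leq1$,
\[
\fr U\lesssim r^{-n}\int_{B_{\Lambda r}(y)}\big(r|\nabla m|+|m-M|+\ve\big)+\Lambda^{-1}\beta U .
\]
\end{lemma}
\begin{proof}
Let $r=1$. Since $\nu\wedge\nu=0$, we have $\Rc(z)=-\int\nabla\gamma\wedge M$, where the wedge acts on the first factor of $M$. Using $\int\nabla f=-\int f\vec H$ we obtain, for any decaying $f$,
\[
\Big|\int\nabla f\wedge M\Big|\lesssim\int|\nabla f||M-m|+|f|\big(|\nabla m|+|\vec H|\big).
\]
Let $\zeta$ be a cutoff for $B_{\Lambda/2}(y)\subset B_\Lambda(y)$. Apply the inequality to $f=\gamma\zeta$ with the given $m$, and to $f=\gamma(1-\zeta)$ with the constant field $M_y$. We conclude by
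\begin{equation}\label{eq:gauss}
\gamma(x)^{3/4}e^{-|z-y|^2/8}\leq e^{-|x-y|^2/11}
\end{equation}
and $|\vec H|\leq\ve(1+|x-y|)$.
\end{proof}

\subsection*{Sparse sheets}
\begin{lemma}\label{lem:sparse}
Given $\epsilon>0$ there is $\eta_1>0$ such that the set $\Sc=\{U\leq\eta_1\Theta\}$ contributes at most $\epsilon\Gc$ to $\Xc$.
\end{lemma}
\begin{proof}
Let $Y$ be the integral term in \ref{lem:m}, and take $\ve_1\leq1/\Lambda$. Then
\[
U\fe\beta\lesssim\Lambda^{-1}X+\Lambda Y^2/U .
\]
On $\Sc$ we have $\omega\lesssim\omega^*$ by \ref{lem:weights}(iv). So by \eqref{eq:star} the first term contributes $\lesssim\Gc/\Lambda$. We fix $\Lambda$ large, and from now on constants may depend on it.

Suppose that $2^{-j-1}<U/\Theta\leq2^{-j}$ at $(y,s)\in\Sc$. Let $\tau=2^{-j/20}$ and $s'=\tau s$, and choose $m(x)=\langle M\rangle_{x,s'}/U(x,s')$. Then
\[
r|\nabla m|+|m-M|+\ve\lesssim\tau^{-1/2}\beta(x,s').
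\]
By Cauchy--Schwarz and \ref{lem:avg}(i),
\[
Y^2\lesssim\tau^{-3/2}r^{-n}\int_{B_{\Lambda r}(y)}X(x,s').
\]
For $x\in B_{\Lambda r}(y)$, \ref{lem:weights}(ii) gives $\Theta(x,s')\sim2^{-j/2}\Theta(y,s)$, while $F(x,s')\lesssim2^{-j}\Theta(y,s)$. If $\eta_1$ is small, \ref{lem:weights}(iv) then gives $\omega^*(x,s')\gtrsim(2^{-j/2}\Theta(y,s))^{\delta-1}$. Since $\frac1{40}+\frac1{10}-\frac{1-\delta}2\leq-\frac13$, we find
\[
\frac{\omega Y^2}{Us}\lesssim2^{-j/3}\,\omega U^{-\delta}\Big(\frac\Theta U\Big)^{9/10}\int\Gamma(x,y)\frac{(\omega^*X)(x,s')}{s'} .
\]
We integrate using \ref{lem:avg}(iii) and \eqref{eq:star}, and sum over $j$. The result is $\lesssim\eta_1^{1/3}\Gc$, so it suffices to take $\eta_1$ small.
\end{proof}

\subsection*{The twist}
\begin{lemma}\label{lem:twist}
There is a function $\ff\geq0$ with $\ft\lesssim\beta^2+\ff$ and $\iint_{\Sc^c}\omega U\ff^{6/5}/s\lesssim_{\eta_1}\Bc$.
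\end{lemma}
\begin{proof}
Fix $s$, and let $s_i=4^{-i}s$ and $\alpha=1/32$. At $x\in\Sigma$ we define
\[
\langle f\rangle_i^*=\sum_{l=0}^i4^{-10(i-l)}\langle f\rangle_{x,s_l},\qquad K_i=\langle1\rangle^*_i,\qquad Z_i=\big\{x:\langle\theta(\cdot,x)^2\rangle_i^*\geq c_0\,2^{-2\alpha i}K_i\big\},
\]
where $c_0$ is a small absolute constant. We set
\[
\ff(y,s)=U^{-1}\sum_{i\geq0}2^ir^{-n}\int_{Z_i\cap B_{\sqrt r/2}(y)}e^{-|x-y|^2/11s}.
\]

\emph{Step 1: orienting $\Sigma$ away from the sets $Z_i$.}
We rescale to $r=1$ and use the notation in the proof of \ref{prop:local}. By \eqref{eq:Rcomp} it suffices to estimate $\Rc_{ij;e}$.

The function $f_i=\langle\vartheta^2\rangle_i^*/K_i$ is $O(2^i)$-Lipschitz, and
\[
|f_i-\vartheta^2|\leq2\big(\langle\theta^2\rangle_i^*/K_i\big)^{1/2}.
\]
By \eqref{eq:emb} the right side is $O_\Sigma(2^{-i})$, locally uniformly. Therefore $G=\sup_i(f_i+2^{-\alpha i}/10)$ is locally a finite maximum, and $G\geq\vartheta^2$. If the maximum is attained at $i\geq1$, then $f_i-f_{i-1}\gtrsim2^{-\alpha i}$. For small $c_0$ the point then lies in $Z_i\cup Z_{i-1}$.

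Let $\zeta$ be a cutoff function of $G$, equal to $1$ where $G\leq\frac14$ and to $0$ where $G\geq\frac12$. Then almost everywhere
\[
1-\zeta+|\nabla\zeta|\lesssim f_0+\sum_i2^i\mathbf 1_{Z_i},\qquad f_0\leq e^{2|x|}\beta_0^2 .
\]
Let $\zeta_1$ be a cutoff for the concentric balls about $y$ whose original radii are $\sqrt r/4$ and $\sqrt r/2$. The function $\varsigma=\zeta\zeta_1\operatorname{sgn}\nu_e$ is Lipschitz. The field $\nu_je_i-\nu_ie_j$ is tangent to $\Sigma$ and divergence free, so $\int\nabla(\gamma\varsigma)\cdot(\nu_je_i-\nu_ie_j)=0$. On the other hand $\Rc_{ij;e}=-\int\nu_e\nabla\gamma\cdot(\nu_je_i-\nu_ie_j)$. Hence
\[
|\Rc_{ij;e}|\lesssim\int\gamma^{3/4}\big(\vartheta^2+1-\zeta\zeta_1+|\nabla(\zeta\zeta_1)|\big).
\]
We multiply by $e^{-|z-y|^2/8}$ and use \eqref{eq:conv} and \eqref{eq:gauss}. The terms coming from $\zeta_1$ are $O(\ve^2U)$, and we obtain $\ft\lesssim\beta^2+\ff$.

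\emph{Step 2: the cost of the sets $Z_i$.}
Since $K_i\geq U(x,s_i)$, \ref{lem:avg}(i) gives $r^{-n}\int e^{-|x-y|^2/11s}K_i^{-1}\lesssim2^i$. By H\"older's inequality, first in $x$ and then in $i$,
\begin{equation}\label{eq:ff}
U\ff^{6/5}\lesssim\sum_i2^{3i/2}r^{-n}\int_{Z_i\cap B_{\sqrt r/2}(y)}e^{-|x-y|^2/11s}\Big(\frac{K_i}{U(y,s)}\Big)^{1/5}.
\end{equation}
Let $(y,s)\notin\Sc$ and let $x$ be in the domain of integration. Until further notice, constants may depend on $\eta_1$ and contain factors $e^{C|x-y|/r}$. Thus $\Theta(x,s)\sim U(x,s)\sim U(y,s)$. A subscript $l$ denotes evaluation at $(x,s_l)$.

As $x\in Z_i$, there is $l\leq i$ with $4^{10(i-l)}K_i\lesssim2^{3\alpha i}X_l$. Moreover $\Theta_l\lesssim K_l+4^{-10l}\Theta(x,s)\lesssim K_l$. Altogether
\[
U_l+\Theta_l\lesssim K_l\leq4^{10(i-l)}K_i\lesssim2^{3\alpha i}X_l\lesssim2^{3\alpha i}U_l\lesssim2^{3\alpha i}\Theta_l .
\]
Let $\mathfrak b=\omega U\beta^{13/6}/s$ be the integrand of $\Bc$. Since $\omega\geq\Theta^{\delta-1}$ and $\delta\leq1/5$, these inequalities give
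\[
\mathfrak b_l\gtrsim2^{-7\alpha i}\,4^l\,\Theta_l^\delta/s,\qquad\Big(\frac{K_i}{U(y,s)}\Big)^{1/5}\lesssim2^{\alpha i}\,4^{l-i}\Big(\frac{\Theta_l}{U(y,s)}\Big)^\delta .
\]
We insert this in \eqref{eq:ff} and absorb the exponential factors in the Gaussian. As $\frac32-2+8\alpha=-\frac14$,
\[
\frac{\omega U\ff^{6/5}}s\lesssim_{\eta_1}\sum_i\sum_{l\leq i}2^{-i/4}\,\omega U^{-\delta}\int\Gamma(x,y)\,\mathfrak b(x,4^{-l}s).
\]
The lemma follows from \ref{lem:avg}(iii).
\end{proof}

\subsection*{Sheets that bend together}
For each $k$ we construct a field $m_k$ which records the average tangent plane at the scale where about $k$ sheets are seen.

\begin{lemma}\label{lem:mk}
For $2\leq k\leq\lambda/4$ there are smooth matrix fields $m_k$ with $|m_k|\leq1$, and functions $h_k\geq0$, on $\Sigma\cap B_R$ with the following properties.
\begin{enumerate}[(i)]
\item $|\nabla m_k|\lesssim h_k$.
\item If $\sigma\leq s$ and $\Theta(x,\sigma)>2k$, then $|m_k-M|\lesssim rh_k+\big((\sigma/s)^{10}\Theta(x,s)/k\big)^{1/2}$ at $x$.
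\item $\int_2^{\lambda/4}k^{\delta-1}\int h_k^2\,d\mu\,dk\lesssim\Gc$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbf M(y,s)=\int\rho\,M_x$, $\bar M=\tilde{\mathbf M}/\Theta$ and $Q=\tilde J/\Theta\leq1/s$. We claim that
\begin{equation}\label{eq:Mbar}
|\nabla\bar M|\lesssim Q^{1/2}+b^{62},\qquad|D\bar M|\lesssim\frac{D\Theta}\Theta+(sQ)^{1/2}+\mathbf 1_{\{\ve>1\}} .
\end{equation}

For the first estimate, $\Theta\nabla\bar M=\tilde f+(M_y-\bar M)\nabla\Theta$, where $f=\int\nabla_y\rho\,(M_x-M_y)$. The second term is $\lesssim\Theta Q^{1/2}$. At scales with $\ve\leq1$ we have $|f|\lesssim(UJ)^{1/2}$, and these scales contribute $\lesssim\Theta Q^{1/2}$ because $\tilde V\lesssim\Theta$. At the other scales $|f|\lesssim\lambda b^2$. They contribute $\lesssim\lambda b^2\min\{1,sb^4\}^{10}$, while $\Theta\gtrsim\lambda\min\{1,s/b^2\}^{10}$ by \ref{lem:comp}.

For the second estimate, $D\bar M=10(F\bar M-\mathbf M)/\Theta$. This is bounded, and
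\[
\Theta|D\bar M|\lesssim\widetilde{\sqrt{FI}}+\sqrt{FI}.
\]
For $\sigma\geq s$ we have $\sqrt{F(\sigma)I(\sigma)}\leq\sqrt{2F(s)I(\sigma)}+2(F(\sigma)-F(s))$. So the first term is $\lesssim(s\Theta\tilde J)^{1/2}+D\Theta$. If $\ve\leq1$, then $I(s)\lesssim I(\sigma)$ for $\sigma\in[2s,3s]$, so that $I\lesssim s\tilde J$. This proves \eqref{eq:Mbar}.

Let $\kappa$ be smooth and nondecreasing, with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$. Let $T_k=\{s:k\leq\Theta\leq2k\}$, which is a compact interval depending on the point. We define
\[
m_k=\int_0^\infty\bar M\,D[\kappa(\Theta/k)]\frac{ds}s,\qquad h_k=\int_{T_k}\Big(Q^{1/2}\frac{D\Theta}\Theta+s^{1/2}Q\Big)\frac{ds}s+b^{62}.
\]
Thus $m_k$ is an average of the matrices $\bar M$. Integrating by parts in $s$,
\[
\nabla m_k=\int_0^\infty\Big(\nabla\bar M\,D[\kappa(\Theta/k)]-D\bar M\,\nabla[\kappa(\Theta/k)]\Big)\frac{ds}s .
\]
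Now (i) follows from \eqref{eq:Mbar}, $|\nabla\Theta|\lesssim\Theta Q^{1/2}$ and $\int_{T_k}(D\Theta/\Theta)\frac{ds}s=\log2$.

In (ii), every $\sigma'\in T_k$ satisfies $\sigma'\leq\sigma$. We use $|\bar M-M|^2\leq2\tilde I/\Theta$ at the scale $\sigma'$, together with $\tilde I(\sigma')\leq s\tilde J(\sigma')+(\sigma/s)^{10}\Theta(s)$.

For (iii), let $S=\int_{T_k}s^{1/2}Q\frac{ds}s$. Since $Q\leq1/s$, the scales $s\geq16/S^2$ contribute at most $S/2$. H\"older's inequality on the remaining scales gives
\[
S\lesssim\Big(\int_{T_k}s^{1/2}Q^{3/2}\frac{ds}s\Big)^{2/3}S^{-1/3}.
\]
Therefore
\[
h_k^2\lesssim\int_{T_k}\Big(Q\frac{D\Theta}\Theta+s^{1/2}Q^{3/2}\Big)\frac{ds}s+b^{124},
\]
and the left side of (iii) is
\[
\lesssim\iint\Theta^{\delta-2}D\Theta\,\tilde J+\iint\Theta^\delta s^{1/2}Q^{3/2}+\frac{\lambda^{1+\delta}}\delta .
\]
The first term is $\lesssim\iint\omega^*J$. By H\"older's inequality and $\tilde V\lesssim\Theta$, the second is $\lesssim\iint\omega I^{3/2}V^{-1/2}/s$. This is $\lesssim\Bc$ up to a negligible quantity.
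\end{proof}

\begin{lemma}\label{lem:bend}
For every $\eta>0$ we have $\iint_{\Sc^c\cap\{\fr\geq\eta\}}\omega U/s\lesssim_{\eta,\eta_1}E+\delta\Gc$.
\end{lemma}
\begin{proof}
All constants may depend on $\eta$ and $\eta_1$. Let $(y,s)$ be in the domain of integration, so that $U\sim\Theta$. We apply \ref{lem:m} with $\Lambda$ a large multiple of $1/\eta$, and with $\ve_1$ small. With $B=B_{\Lambda r}(y)$, every admissible $m$ then satisfies
\begin{equation}\label{eq:lower}
U\lesssim r^{-n}\int_B\big(r|\nabla m|+|m-M|\big),\qquad\text{while}\qquad\Hc^n(\Sigma\cap B)\lesssim r^nU .
\end{equation}

Let $2\leq k\leq c_1\Theta(y,s)$, where $c_1\leq1/4$ is small, and put $\tau=(k/\Theta(y,s))^{1/2}$. By \ref{lem:avg}(i), the points $x\in B$ with $\Theta(x,\tau s)\leq2k$ have measure
\[
\lesssim r^nk\tau^{-1/2}\lesssim c_1^{3/4}r^nU .
\]
At the other points of $B$, \ref{lem:mk}(ii) gives $|m_k-M|\lesssim rh_k+c_1^2$. So if $c_1$ and $c_2$ are small, \eqref{eq:lower} implies
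\[
U\lesssim r^{-n}\int_B\Psi(rh_k),\qquad\text{where }\Psi(h)=h\mathbf 1_{\{h\geq c_2\}} .
\]
Taking $m=M$ in \eqref{eq:lower} gives the same inequality with $|A|$ in place of $h_k$.

The factor $\delta$ comes from the elementary inequality
\[
U^\delta\lesssim1+\delta\int_2^{\max\{2,c_1\Theta\}}k^{\delta-1}dk .
\]
It shows that $U^{1+\delta}\lesssim\int\Gamma(x,y)G(x,s)$, where
\[
G=\Psi(r|A|)+\delta\int_2^{\max\{2,\lambda/4\}}k^{\delta-1}\Psi(rh_k)\,dk .
\]
By \ref{lem:avg}(iii), the integral in the statement is $\lesssim\iint G/s$. Since $\int_0^\infty\Psi(rh)s^{-2}ds\lesssim h^2$, we conclude by \ref{lem:mk}(iii).
\end{proof}

\begin{proof}[Proof of \ref{prop:err}]
Choose $\eta_1$ by \ref{lem:sparse}, with $\epsilon/2$ in place of $\epsilon$. On $\Sc^c\cap\{\fr\leq\eta\}$, \ref{lem:twist} gives $\fe\lesssim\min\{\eta,\beta^{4/3}+\ff\}+\ve\beta$. By Young's inequality and $\beta\leq2$,
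\[
\fe\beta\lesssim\eta^{1/8}\big(\beta^{7/6}+\ff^{7/8}\big)\beta+\ve\beta^2\lesssim\eta^{1/8}\big(\beta^{13/6}+\ff^{6/5}\big)+C_\eta\ve^{13/6}.
\]
By \ref{lem:twist} and \ref{lem:avg}(iv), this set contributes at most $C_{\eta_1}\eta^{1/8}\Gc$ plus a negligible quantity. We fix $\eta$ so that $C_{\eta_1}\eta^{1/8}\leq\epsilon/2$. On the remaining set we use $\fe\beta\lesssim1$ and \ref{lem:bend}.
\end{proof}

\section{Main results}\label{S:main}

\begin{theorem}\label{thm}
For every $n\geq2$ there are $\delta,R,C>0$, depending only on $n$, such that every properly embedded self-shrinker $\Sigma\subset\R^{n+1}$ satisfies
\[
\lambda^{1+\delta}\leq C\int_{\Sigma\cap B_R}(1+|A|^2)\,d\Hc^n .
\]
If $n=2$ and $g$ is the genus of $\Sigma\cap B_{2R}$, then $\lambda\leq C(1+g)^{1/(1+\delta)}$.
\end{theorem}
\begin{proof}
By \ref{prop:int} and \ref{prop:err} there is $C_*=C_*(n)$ such that for every $\epsilon>0$
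\[
\Gc\leq C_*\big(E+\lambda/\delta+\epsilon\Gc+C_\epsilon E+(1+C_\epsilon)\delta\Gc\big).
\]
Neither $C_*$ nor $C_\epsilon$ depends on $\delta$. We choose $\epsilon=1/(4C_*)$, and then $\delta\leq1/20$ with $C_*(1+C_\epsilon)\delta\leq1/4$. Since $\Gc$ is finite, we obtain
\[
\lambda^{1+\delta}\leq\Gc\leq C(E+\lambda).
\]
With \eqref{eq:area} this is the first claim.

For $n=2$ we use Ilmanen's local Gauss--Bonnet estimate \cite[Theorem 3]{Ilm}. It bounds $\int_{B_R}|A|^2$ by a constant times the sum of $\int_{B_{2R}}|\vec H|^2$, the genus of $\Sigma\cap B_{2R}$, and the supremum of the area ratios. By \eqref{eq:area} and $|\vec H|\leq|x|/2$ this gives $E\leq C(g+\lambda)$. Hence $\lambda^{1+\delta}\leq C(g+\lambda)$, and the second claim follows.
\end{proof}

\begin{corollary}\label{cor:main}
There are universal constants $c,C,\delta>0$ such that the following hold.
\begin{enumerate}[(i)]
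\item Suppose a properly embedded self-shrinker in $\R^3$ has $k$ ends asymptotic to regular cones whose links have length at least $\pi$. Then its genus is at least $ck^{1+\delta}-1$. This applies in particular to ends that are graphs over a plane, as in \cite{SZ}.
\item Consider the mean curvature flow of a closed embedded surface of genus $g$ in $\R^3$. At the first singular time its Gaussian density at every point is at most $C(1+g)^{1/(1+\delta)}$, whatever the area or entropy of the initial surface.
\end{enumerate}
\end{corollary}
\begin{proof}
In (i), the Gaussian area ratios centred at the origin are at most $\lambda$. As the scale tends to infinity, their lower limit is at least the total length of the $k$ links divided by $2\pi$. So $\lambda\geq k/2$, and we apply \ref{thm}. The link of a conical end which is a graph over a plane winds around the vertical axis. For the nearly flat ends of \cite{SZ} its length is close to $2\pi$.

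In (ii), every tangent flow is supported on a properly embedded self-shrinker of genus at most $g$ \cite{Ilm}, and it has multiplicity one \cite{BK}. The density is the entropy of this self-shrinker, so \ref{thm} applies.
\end{proof}

\end{document}
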